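# Timelike sectional curvature bounds imply timelike Ricci curvature bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Lorentzian analogue of Petrunin's theorem. A finite-dimensional globally hyperbolic space with timelike curvature bounded below, in the sense of triangle comparison, satisfies the sharp timelike curvature-dimension condition. No measure or manifold structure is assumed. We first show that such a space has integer dimension, a canonical volume measure, and asymptotically Minkowskian bi-Lipschitz charts at almost every point. We also obtain a precompactness theorem for diamonds.

## 1. Introduction

Synthetic Lorentzian geometry has two notions of lower curvature bound. Kunzinger and Sämann [KS] bound timelike sectional curvature by triangle comparison. Cavalletti and Mondino [CM], followed by Braun [Br], bound timelike Ricci curvature by optimal transport. Beran, Napper and Rott [BNR, §4.2] point out that it is not known whether the first notion implies the second. In positive signature this implication is Petrunin's theorem [Pe], which rests on the structure theory of Burago, Gromov and Perelman [BGP].

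The implication is known for smooth spacetimes, by combining [BKOR] with [Mc2]. For nonsmooth spaces with lower sectional bounds, the main known results are globalization [BHNR], splitting [BORS], the diameter bound [BNR], and the equivalence of the comparison conditions [BS, BKR]. To my knowledge, neither a structure theory in arbitrary dimension nor a measure contraction property was known for these spaces. We prove the structure theory and the full implication.

### Setting

Fix $\kappa\in\mathbb R$. Let $\operatorname{sn}$ solve $\operatorname{sn}''+\kappa\operatorname{sn}=0$ with $\operatorname{sn}0=0$ and $\operatorname{sn}'0=1$. Put $\operatorname{cs}=\operatorname{sn}'$, $\operatorname{ct}=\operatorname{cs}/\operatorname{sn}$ and $\operatorname{md}r=\int_0^r\operatorname{sn}$. Let $D=\pi/\sqrt\kappa$ if $\kappa>0$, and $D=\infty$ otherwise.

A **$\kappa$-space** is a connected, locally compact, separable metrizable space $X$ with the following structure.

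1. There is a closed partial order $\le$ with compact causal diamonds.
2. There is a continuous $\tau:X^2\to[0,D)$ that vanishes unless $x\le y$ and satisfies the reverse triangle inequality. Write $x\ll y$ if $\tau(x,y)>0$. The diamonds $I(x,y)=\{w:x\ll w\ll y\}$ form a basis of the topology.
3. Any $x\ll y$ are joined by a *geodesic*, that is, a continuous $\gamma:[0,1]\to X$ with $\tau(\gamma_s,\gamma_t)=(t-s)\tau(x,y)$ for $s<t$.
4. Points $p,q$ on the sides of any timelike geodesic triangle satisfy $\tau(p,q)\le\tau(\bar p,\bar q)$, where $\bar p,\bar q$ are comparison points in the model plane $\mathbb L^2(-\kappa)$.

This covers connected, globally hyperbolic, regular Lorentzian length spaces with $\tau<D$ and global timelike curvature bounded below by $K=-\kappa$, in the convention of [KS, BNR]. For $\kappa>0$, the bound $\tau<D$ follows from the Bonnet–Myers theorem of [BNR] under its nondegeneracy hypothesis. For the passage from local to global bounds, see [BHNR].

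A **window** is a nonempty diamond $\Omega=I(a,b)$ together with a point $o\ll a$. It carries the Sormani–Vega null distance [SV] of $T=\tau(o,\cdot)$:
$$d(x,y)=\inf\sum_i|T(x_{i+1})-T(x_i)|.$$
The infimum is over chains in $\Omega$ from $x$ to $y$ whose consecutive points are timelike related, in either order. We call $X$ **finite-dimensional** if some nonempty open subset of some window has finite Hausdorff dimension.

### Results

Let $\omega_n$ be the volume of the Euclidean unit $n$-ball.

**Theorem A (structure).** *Let $X$ be a finite-dimensional $\kappa$-space. There is an integer $n\ge1$ with the following properties.*

1. *$X$ has topological dimension $n$, and every nonempty open subset of a window has Hausdorff dimension $n$.*
2. *There is a Radon measure $\mathfrak m$ of full support that equals $\frac{2\omega_{n-1}}{\omega_n}\mathcal H^n_d$ on every window.*
3. *For $\mathfrak m$-almost every $z$, there is a bi-Lipschitz map $F$ from a neighbourhood of $z$ onto an open subset of $n$-dimensional Minkowski space such that*
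$$\tau(x,y)=\tau_{\rm Mink}(Fx,Fy)+o(d(x,y))\qquad(x,y\to z).$$

*In particular, an open dense subset of full measure is a Lipschitz manifold.*

On a smooth spacetime, $\mathfrak m$ is the usual volume. Put
$$\Theta_t(L)=t^{1/n}\Big(\frac{\operatorname{sn}tL}{\operatorname{sn}L}\Big)^{1-1/n},\qquad e_t(\gamma)=\gamma_t .$$

**Theorem B (sectional implies Ricci).** *Let $X,n,\mathfrak m$ be as above and let $0<p<1$. Let $\Pi$ be a probability measure on geodesics, and put $\mu_t=(e_t)_\#\Pi$. Suppose that $(e_0,e_1)_\#\Pi$ maximizes $\int\tau^p$ among causal couplings of $\mu_0$ and $\mu_1$, with finite value.*

*If $\mu_0=\rho_0\mathfrak m$ and $\mu_1=\rho_1\mathfrak m$, then for each $t\in(0,1)$ we have $\mu_t=\rho_t\mathfrak m$ and*
$$\rho_t(\gamma_t)^{-1/n}\ge\Theta_{1-t}(L)\,\rho_0(\gamma_0)^{-1/n}+\Theta_t(L)\,\rho_1(\gamma_1)^{-1/n}\tag{1.1}$$
*for $\Pi$-almost every $\gamma$, where $L=\tau(\gamma_0,\gamma_1)$. If only one endpoint measure is absolutely continuous, the same holds with the other term omitted.*

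Every optimal coupling concentrated on $\{x\ll y\}$ lifts to such a $\Pi$ by measurable selection. Inequality (1.1) is the pathwise form of the condition $\mathsf{TCD}_p((n-1)\kappa,n)$ of [Br]. That condition follows by integration, with Hölder's inequality for exponents $N>n$. For compactly supported marginals, the entropic conditions $\mathsf{TCD}^e_p$ and $\mathsf{TMCP}^e$ of [CM] follow by Jensen's inequality, as in [EKS]. Constant curvature spacetimes show that the constants are sharp.

Finite dimension is also necessary. In §7 we show that a $\kappa$-space is finite-dimensional if it carries any full-support Radon measure satisfying $\mathsf{TMCP}^e(K',N)$ with $N<\infty$.

**Theorem C (precompactness).** *Fix $\kappa$, $N$, $\delta>0$ and $L<D$. Consider all diamonds $I(a,b)$, in $\kappa$-spaces of dimension at most $N$, for which there are $o\ll a\ll b\ll o'$ with*
$$\tau(o,a)\ge\delta,\qquad\tau(b,o')\ge\delta,\qquad\tau(o,o')\le L.$$
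*Every sequence of these diamonds has a subsequence converging to a compact space with continuous time separation. Convergence is in the Lorentzian Gromov–Hausdorff sense of [MiS]: there are correspondences whose distortion of $\tau$ tends to zero.*

Earlier precompactness theorems under curvature bounds also require control of a compact Cauchy hypersurface [MoS, Theorem 8.9], or concern generalized cones [CGS, Ke].

I do not prove that $\mathfrak m$ equals the diamond measure of [McS], or that finite topological dimension alone implies finite dimension in the above sense.

**Method.** Sections 2–5 adapt the open-map argument of [BGP] and Plaut's Baire category argument [Pl]. The main Lorentzian input is Lemma 2.2, which is uniform as directions approach the light cone. Petrunin's proof uses parallel transport and second-order calculus. In §6 we avoid both: the unknown second-order part of a Kantorovich potential occurs twice, with opposite signs, and cancels on averaging. This replaces the determinant inequality in the smooth argument of [CMS].

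## 2. Comparison

Write $|xy|=\max\{\tau(x,y),\tau(y,x)\}$. Write $x\sim y$ if $|xy|>0$, and put $U_p=\{x:x\sim p\}$. On $U_p$ define
$$f_p(x)=\tau(p,x)-\tau(x,p).$$
This function increases towards the future. Until §6, geodesics have unit speed and may be past-directed. We use statements together with their time reverses. The symbol $D_\sigma$ denotes the one-sided derivative along a geodesic $\sigma$ at its initial point.

The model law of cosines is expressed by
$$\Phi(a,b,c)=\operatorname{md}a+\operatorname{cs}a\operatorname{md}b-c\operatorname{sn}a\operatorname{sn}b=\operatorname{md}(a-b)-(c-1)\operatorname{sn}a\operatorname{sn}b .$$
For pairwise timelike related $x,y,z$, define $\tilde c_x(y,z)$ by
$$\operatorname{md}|yz|=\Phi(|xy|,|xz|,\tilde c_x(y,z)).$$
If $y,z$ lie on the same side of $x$, then $\tilde c_x\ge1$. Otherwise $\tilde c_x\le-1$, and we write $\tilde c_x(y,z)=-\cosh\theta_x(y,z)$ with $\theta_x\ge0$.

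If $x\ll w\ll y$, $\tau(w,y)\ge\delta$ and $\tau(x,y)\le L<D$, the definition gives
$$\cosh\theta_w(x,y)\le C(\kappa,\delta,L)\,\frac{\tau(x,y)-\tau(w,y)}{\tau(x,w)}.\tag{2.1}$$

For geodesics $\alpha,\beta$ from $x$, triangle comparison implies that $\tilde c_x(\alpha_s,\beta_t)$ is nonincreasing in $(s,t)$ wherever it is defined (compare [BS]). Define
$$\langle\alpha,\beta\rangle=\sup_{s,t}\tilde c_x(\alpha_s,\beta_t)\in(-\infty,-1]\cup[1,\infty].$$
The definition of $\tilde c$ also gives
$$-D_\beta|\alpha_s\,\cdot|=\lim_{t\downarrow0}\tilde c_x(\alpha_s,\beta_t),\quad\text{which increases to }\langle\alpha,\beta\rangle\text{ as }s\downarrow0.\tag{2.2}$$

**Lemma 2.1.**

(a) *If $\langle\alpha,\beta\rangle\le c<\infty$, then $\operatorname{md}|\alpha_s\beta_t|\ge\Phi(s,t,c)$.*

(b) *Along a geodesic $\sigma$ in $U_p$, the function $h(t)=\operatorname{md}|p\sigma_t|$ satisfies $h''+\kappa h\ge1$ in distributions.*

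(c) *If $\sigma^\pm$ are the two halves of a geodesic at an interior point $x$, then $\langle\sigma^+,\beta\rangle+\langle\sigma^-,\beta\rangle\le0$ for every geodesic $\beta$ from $x$.*

(d) *Geodesics do not branch.*

*Proof.* (a) If $\alpha_s\sim\beta_t$, this is the definition. Otherwise the orientations agree, and we may assume $s\le t$. Let $s_0\in(0,s]$ be the first parameter with $|\alpha_{s_0}\beta_t|=0$. By continuity, $\Phi(s_0,t,c)\le0$. Also $\Phi(t,t,c)\le0$. Since $\Phi(\cdot,t,c)$ solves $h''+\kappa h=1$ and $t-s_0<D$, it is nonpositive on $[s_0,t]$.

(b) By comparison, on each subinterval $h$ lies below the solution of $h''+\kappa h=1$ with the same boundary values.

(c) By (b), $D_{\sigma^+}|\beta_s\cdot|+D_{\sigma^-}|\beta_s\cdot|\ge0$. Apply (2.2).

(d) If $\beta$ also continues $\sigma^-$, then $\langle\sigma^-,\beta\rangle=-1$. Hence $\langle\sigma^+,\beta\rangle=1$ by (c). By (a), $\beta_s$ lies in the diamond with tips $\sigma^+_{s\pm\varepsilon}$ for every small $\varepsilon$. Thus $\beta_s=\sigma^+_s$. ∎

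**Lemma 2.2.** *Along a future-directed geodesic $\sigma$ in $I(p,q)$, for almost every $t$,*
$$e^{-\theta}\le\frac{(f_p\circ\sigma)'(t)}{(f_q\circ\sigma)'(t)}\le e^{\theta},\qquad\theta=\theta_{\sigma_t}(p,q).$$

Both functions are continuous, and they are locally Lipschitz in the interior by Lemma 2.1(b). So the lemma also compares their increments.

*Proof.* Let $x=\sigma_0$ be an interior point where the two derivatives exist. Call them $a$ and $b$; both are at least $1$. Let $\beta$ join $x$ to $q$. By Lemma 2.1(c) and (2.2),
$$\langle\sigma^+,\beta\rangle\le-\langle\sigma^-,\beta\rangle\le b.$$
Fix $\vartheta>\theta$ and put $\lambda=b(1+\coth\vartheta)$. Then $1+\lambda^2-2\lambda b>b^2/\sinh^2\vartheta$. Lemma 2.1(a) therefore gives $\tau(\sigma_t,\beta_{\lambda t})\ge tb/\sinh\vartheta$ for small $t>0$.

Monotonicity of $\tilde c$ gives $\tau(p,\beta_{\lambda t})\le\tau(p,x)+\lambda t\cosh\vartheta+o(t)$. The reverse triangle inequality for $p\ll\sigma_t\ll\beta_{\lambda t}$ now yields
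$$a\le\lambda\cosh\vartheta-b/\sinh\vartheta=be^{\vartheta}.$$
Let $\vartheta\downarrow\theta$. Reversing time gives the other bound. ∎

## 3. The null distance

Fix a window $\Omega=I(a,b)$ with base point $o$, and fix $o'\gg b$. In the next lemma, $C$ depends only on $\kappa$, a positive lower bound for $\tau(o,a)$ and $\tau(b,o')$, and an upper bound $L<D$ for $\tau(o,o')$.

**Lemma 3.1.** *The following hold in $\Omega$, together with their time reverses.*

(a) $|\tau(x,y)^2-\tau(x,y')^2|\le C\,d(y,y')\,\big(d(x,y)+d(y,y')\big)$.

(b) *If $p\ll x\ll y$, then* $d(x,y)\le C\dfrac{d(p,y)}{\tau(p,x)}\big(\tau(p,y)-\tau(p,x)\big)$.

(c) *$d$ is a metric inducing the topology. The metrics of two windows are locally bi-Lipschitz equivalent.*

(d) *Let $\alpha,\beta$ be equally oriented geodesics from $z$ to $y,y'$, of lengths at least $\delta$. If $\big||zy|-|zy'|\big|\le r$ and $\langle\alpha,\beta\rangle\le1+r^2$, then $d(y,y')\le C_\delta r$.*

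*Proof.* For $x\ll y$ we have $\tau(x,y)\le T(y)-T(x)=d(x,y)$. Two points of a diamond $I(p,q)\subset\Omega$ have a common predecessor in it. So, when $o\ll p$, its diameter is at most $2(T(q)-T(p))$.

By (2.1) and Lemma 2.2, increments of $T=f_o$ and $f_{o'}$ are comparable in $\Omega$. Thus (2.1) gives $\cosh\theta_w(x,o')\le Cd(x,w)/\tau(x,w)$ for $x\ll w$. Along future-directed geodesics in $\Omega\cap I^+(x)$, Lemma 2.2 now gives
$$\frac{\tau(x,\cdot)}{C\,d(x,\cdot)}\,T'\le f_x'\le\frac{C\,d(x,\cdot)}{\tau(x,\cdot)}\,T'.$$
The left inequality integrates to (b).

The right inequality says $(f_x^2)'\le Cd(x,\cdot)T'$. For $w\ll w'$, integrate it over the part of a geodesic from $w$ to $w'$ that lies in $I^+(x)$. This gives
$$0\le\tau(x,w')^2-\tau(x,w)^2\le Cd(x,w')\,d(w,w').$$
Summing along an almost minimizing chain proves (a). For the time reverses, exchange $o$ and $o'$.

Diamonds with tips close to $x$ form a neighbourhood basis at $x$, since tips can be moved along geodesics towards $x$. These diamonds have small diameter, and by (a) each contains a $d$-ball about $x$. This proves the first part of (c). Near a point common to two windows, the increments of both time functions are comparable with those of $f_q$, for a fixed future point $q$. Short chains stay near the point, which proves the second part.

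For (d), assume that the geodesics are future-directed and that $r>0$ is small. Let $y_1=\alpha_{|zy|-\Lambda r}$. For a large constant $\Lambda$, Lemma 2.1(a) gives
$$\operatorname{md}|y_1y'|\ge\operatorname{md}((\Lambda-1)r)-Cr^2>0.$$
Hence $y_1\ll y'$. Apply (b), with $p=z$, to the pairs $(y_1,y)$ and $(y_1,y')$. ∎

Local Lipschitz properties and Hausdorff null sets are therefore independent of the window. Any two timelike related points lie in a common window. Hence $f_p$ is locally Lipschitz on $U_p$. Also, geodesics from $x$ to $p$ have bounded $d$-speed near $x$, locally uniformly in $x\in U_p$.

## 4. Tangent spaces and dimension

Call $p\in U_z$ **straight at $z$** if for every $\delta>0$ there is $q$ on the other side of $z$ with $\theta_z(p,q)<\delta$. By monotonicity, all points other than $z$ on a geodesic from $z$ to such a $p$ are also straight at $z$. Call $z$ **regular** if the points straight at $z$ are dense in $U_z$.

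For fixed $p$, the points at which $p$ is straight form a $G_\delta$ subset of $U_p$. This subset is dense, because it contains the interior points of all geodesics from $p$. So for every countable dense $P\subset X$, the set
$$\mathcal R(P)=\{z:\text{every }p\in P\cap U_z\text{ is straight at }z\}$$
is residual. It consists of regular points.

**Lemma 4.1.** *Let $p$ be straight at $z$.*

(a) *For each $\varepsilon>0$ there is a diamond $V\ni z$ such that, along any one geodesic in $V$, all difference quotients of $f_p$ agree up to a factor $1+\varepsilon$.*

(b) *If $\alpha$ joins $z$ to $p$, then $D_\sigma|p\,\cdot|=-\langle\alpha,\sigma\rangle$ for every geodesic $\sigma$ from $z$. Hence, if $q$ is also straight and $\beta$ joins $z$ to $q$, the number*
$$g_z(p,q):=|\langle\alpha,\beta\rangle|=|D_\beta f_p|=|D_\alpha f_q|\in[1,\infty)$$
*is independent of the choice of $\alpha$ and $\beta$.*

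(c) *If $q$ is straight at $z$, $x_i\to z$, and $\beta^i$ joins $x_i$ to $q$, then $|D_{\beta^i}f_p|\to g_z(p,q)$.*

*Proof.* Assume $p\ll z$, and choose $p^*\gg z$ with $\theta_z(p,p^*)<\delta$.

(a) Along a future-directed geodesic in $V$, Lemma 2.1(b) gives $(\operatorname{md}|p\cdot|)''\ge-1$ and $(\operatorname{md}|p^*\cdot|)''\ge-1$. We also have $f_p',f_{p^*}'\ge1$. As $V$ shrinks, lengths tend to zero and $|p\cdot|$, $|p^*\cdot|$ become almost constant. Thus, for almost all $t_1<t_2$,
$$f_p'(t_2)\ge(1-o(1))f_p'(t_1),\qquad f_{p^*}'(t_2)\le(1+o(1))f_{p^*}'(t_1).$$
By Lemma 2.2, the second inequality gives $f_p'(t_2)\le(e^{2\delta}+o(1))f_p'(t_1)$.

(b) We also have $\theta_z(\alpha_s,p^*)<\delta$. By Lemma 2.2, $D_\sigma f_p$ and $D_\sigma f_{\alpha_s}$ agree up to a factor $e^{2\delta}$. Since $\delta$ is arbitrary, they are equal. Apply (2.2).

(c) Take $V$ from (a). For small fixed $s$, the points $\beta^i_s$ eventually lie in a compact subset of $V$. Any limit point $y$ lies at distance $s$ from $z$ on a geodesic from $z$ to $q$. Up to factors $1+\varepsilon$, we have
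$$|D_{\beta^i}f_p|=\frac{|f_p(\beta^i_s)-f_p(x_i)|}{s},\qquad g_z(p,q)=\frac{|f_p(y)-f_p(z)|}{s}.$$
The claim follows. ∎

Let $z$ be regular. Let $T_z$ be the span of the functions $u_p=g_z(p,\cdot)$, for $p$ straight at $z$. It carries the nondegenerate symmetric form $\langle u_p,u_q\rangle=g_z(p,q)$. Put $\log p=|zp|u_p$ if $p\gg z$, and $\log p=-|zp|u_p$ if $p\ll z$.

**Lemma 4.2.** *Let $p_1,\dots,p_k$ be straight at a regular point $z$, with $G=(g_z(p_i,p_j))$ invertible. Put $f=(f_{p_1},\dots,f_{p_k})$. For $x$ near $z$ and $\xi$ near $f(z)$, there is $y$ with*
$$f(y)=\xi,\qquad d(x,y)\le C\|\xi-f(x)\|.$$
*In particular, every neighbourhood of $z$ has positive $\mathcal H^k$-measure.*

*Proof.* Choose straight points $q_j$, on the other side of $z$ from $p_j$, with $\theta_z(p_j,q_j)$ very small. By Lemma 2.2, $g_z(p_i,q_j)$ is close to $G_{ij}$. By Lemma 4.1(c), for $y$ near $z$, the initial derivatives of $f$ along geodesics from $y$ to $p_j$ and to $q_j$ are close to the $j$-th column of $G$ and its negative, in some order.

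So there is $c>0$ such that, whenever $f(y)\ne\xi$, one of these $2k$ geodesics decreases $\|f-\xi\|$ at initial rate at least $c$. Let $C_0$ bound their $d$-speeds near $y$. Minimize
$$\|f(y)-\xi\|+\frac{c}{2C_0}d(x,y)$$
over a small compact ball about $z$. A minimizer satisfies $d(x,y)\le(2C_0/c)\|f(x)-\xi\|$, so it is interior. It must then satisfy $f(y)=\xi$. The last assertion follows because $f$ is Lipschitz near $z$. ∎

A symmetric matrix of rank $k$ has an invertible principal $k\times k$ submatrix. Hence $\dim T_z$ is at most the Hausdorff dimension of any neighbourhood of $z$.

Suppose now that $\dim T_z=k<\infty$. Fix a Euclidean norm $\|\cdot\|$ on $T_z$ and a basis $u_{p_1},\dots,u_{p_k}$. Define $F=F_z$ near $z$, with values in $T_z$, by
$$\langle F(x),u_{p_i}\rangle=f_{p_i}(x)-f_{p_i}(z).$$
By Lemma 4.1(a,b), as straight points $w$ tend to $z$,
$$\log w=F(w)+o(d(z,w)).\tag{4.1}$$

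**Lemma 4.3.** *$T_z$ has signature $(+,-,\dots,-)$.*

*Proof.* Let $\alpha$ join $z$ to a straight future point $p$, and put $u=u_p$. Then $\langle u,u\rangle=1$ and $F(\alpha_s)=su+o(s)$.

For $v$ near $u$, Lemma 4.2 gives $w_s$ with $F(w_s)=sv$ and $d(w_s,\alpha_s)\le Cs\|v-u\|+o(s)$. By Lemma 3.1(a), $z\ll w_s$ for small $s$. Move $w_s$ by $o(s)$ to make it straight. Then $s^{-1}\log w_s\to v$ by (4.1).

Since $g_z\ge1$, it follows that $\langle u,v\rangle^2\ge\langle v,v\rangle$. Taking $v=u+e$ with $e\perp u$ gives $\langle e,e\rangle\le0$. Nondegeneracy completes the proof. ∎

All the $u_p$ lie in one time cone, which we call the future. Write $|W|=|\langle W,W\rangle|^{1/2}$. Relative to a given future timelike vector $v$, write $W=W_\parallel v/|v|+W_\perp$ with $W_\perp\perp v$. For timelike $W,W'$ put
$$\Phi(W,W')=\Phi\Big(|W|,|W'|,\frac{\langle W,W'\rangle}{|W||W'|}\Big).$$

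Call $W$ a **logarithm** of $w\in U_z$ if $W=\lim\log w_i$ for some straight $w_i\to w$. Then $|W|=|zw|$, and (4.1) holds for all logarithms.

**Lemma 4.4.** *Let $z$ be regular with $\dim T_z=k<\infty$, and let $\Omega\ni z$ be a window.*

(a) *Every $w\in U_z$ has a logarithm, which is unique if $w$ is straight. The pairs $(w,W)$ with $w$ in a given compact subset of $U_z$ form a compact set.*

(b) *Logarithms $W,W'$ of $w,w'$ satisfy $\operatorname{md}|ww'|\ge\Phi(W,W')$.*

(c) *Let $\mathcal D$ be the set of logarithms of points of $\Omega\cap U_z$. The map $\exp:\mathcal D\to\Omega\cap U_z$, $W\mapsto w$, is well defined and locally Lipschitz.*

(d) *If $W\in\mathcal D$ and $0<\lambda<1$, then $\lambda W\in\mathcal D$, and $\exp(\lambda W)$ lies on a geodesic from $z$ to $\exp W$.*

(e) *$z$ is straight at $\mathcal H^k$-almost every point of $U_z$.*

*Proof.* (a) For straight $w,q$ on opposite sides of $z$, we have $\langle u_w,u_q\rangle\le\cosh\theta_z(w,q)$. Fixing $q$ gives local boundedness of $\log$, and hence existence and compactness. If $w$ is straight, choose a straight $q$ with $\theta_z(w,q)<\delta$. The directions of all logarithms of $w$ are then within hyperbolic distance $\delta$ of $\pm u_q$. This gives uniqueness.

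For straight points, (b) is Lemma 2.1(a), and the estimate in (c) is Lemma 3.1(d). Both pass to limits. So does (d), by compactness of causal diamonds.

(e) The Borel set $\mathcal D\setminus\bigcup_{\lambda\in\mathbb Q\cap(0,1)}\lambda\mathcal D$ meets each ray at most once, so it is Lebesgue null. Its image under $\exp$ is $\mathcal H^k$-null. By (d), every other point of $\Omega\cap U_z$ is interior to a geodesic from $z$. Countably many windows containing $z$ cover $U_z$. ∎

By (a), logarithms can be chosen in a Borel way.

**From now on, $X$ is finite-dimensional.** Then some regular point has finite-dimensional $T_z$. If $\dim T_z=k<\infty$, Lemma 4.4 shows that $\mathcal H^k$ is locally finite on $U_z$. Hence $\dim T_{z'}\le k$ for every regular $z'\in U_z$. Exchanging $z$ and $z'$ gives equality.

The open sets $U_z$, for regular $z$, cover the connected space $X$, and regular points are dense. So $\dim T_z$ has one finite value $n$ at all regular points. Moreover, $\mathcal H^n$ is locally finite and positive on nonempty open sets.

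Fix a countable dense set $P$ such that each $p\in P$ is straight at $\mathcal H^n$-almost every point of $U_p$. By Lemma 4.4(e), any countable dense set of regular points will do. Then $\mathcal R=\mathcal R(P)$ is dense and has full $\mathcal H^n$-measure.

## 5. Charts and volume

For $z\in\mathcal R$, Lemma 4.4(a) shows that $u_p$ depends continuously on the straight point $p$. We can therefore choose the points $p_1,\dots,p_n$ defining $F=F_z$ in $P$. Write $\Delta=F(y)-F(x)$.

**Proposition 5.1.** *Let $z\in\mathcal R$. Then $F$ maps a neighbourhood of $z$ onto a neighbourhood of $0$ by a bi-Lipschitz homeomorphism, and*
$$\tau(x,y)=\tau_{\rm Mink}(Fx,Fy)+o(d(x,y))\qquad(x,y\to z).\tag{5.1}$$

*Proof.* For $w\in\mathcal R$ near $z$, the matrix $(g_w(p_i,p_j))$ is invertible by Lemma 4.1(c). Since $\dim T_w=n$, we may identify $T_w$ with $T_z$ through the coordinates $\langle\cdot,u_{p_i}\rangle$. As $w\to z$, the scalar products converge, and so does $u_p$ for each $p\in P\cap U_z$.

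Apply Lemma 4.1(a) at $z$ and Lemma 4.1(b) at $w$. They show that every logarithm $Y$ of $y$ at $w$ satisfies
$$Y=F(y)-F(w)+o(d(w,y))\qquad(w,y\to z).\tag{5.2}$$
They also give $f_p(y)-f_p(w)=(1+o(1))\langle u_p,Y\rangle_w$. As $\mathcal R$ is dense, all timelike related pairs $x,y\to z$ satisfy
$$|xy|^2=\langle\Delta,\Delta\rangle+o(d(x,y)^2),\qquad f_p(y)-f_p(x)=\langle u_p,\Delta\rangle+o(d(x,y)).\tag{5.3}$$

Now let $x\ne y$ be arbitrary points near $z$, and put $r=d(x,y)$. Move from $x$ a distance $\Lambda r$ towards a fixed point in the past of $z$. For a large fixed $\Lambda$, Lemma 3.1(a) and a small perturbation give $w\in\mathcal R$ with
$$\tau(w,x)\ge r,\qquad\tau(w,y)\ge r,\qquad d(w,x)\le Cr.$$
Let $W,Y$ be logarithms of $x,y$ at $w$. By (5.2), they are $O(r)$ and $Y-W=\Delta+o(r)$. Lemma 4.4(b) gives
$$|xy|^2\ge\langle\Delta,\Delta\rangle-o(r^2).$$
Together with (5.3), this proves (5.1). The time orientations agree because $x\ll y$ implies $\langle\Delta,u_{p_1}\rangle>0$.

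Suppose that $\Delta=o(r)$ along some sequence of pairs tending to $z$. Fix $\lambda\in(\frac12,1)$. Then
$$\Phi(\lambda W,Y)=\tfrac12(1-\lambda)^2|W|^2+o(r^2)>0.$$
So $x_\lambda=\exp_w(\lambda W)$ lies in the timelike past of both $x$ and $y$. Lemma 3.1(b) gives
$$r\le d(x_\lambda,x)+d(x_\lambda,y)\le C(1-\lambda)r+o(r),$$
with $C$ independent of $\lambda$. This is impossible for $\lambda$ near $1$. Hence $F$ is bi-Lipschitz near $z$. It is open there by Lemma 4.2. ∎

### Proof of Theorem A

Consider a window with $o\in P$, and a point $z\in\mathcal R$ in it. Decompose $T_z$ relative to $u_o$, and let $\|v\|_*=\max\{|v_\parallel|,|v_\perp|\}$. We claim that
$$d(x,y)=(1+o(1))\|\Delta\|_*\qquad(x,y\to z).\tag{5.4}$$
For timelike related pairs this follows from (5.3). Summing along chains gives "$\ge$" for all pairs.

For the converse, fix $\delta>0$. Every $\Delta$ is a sum of at most two vectors in the double cone $|v_\perp|\le(1-\delta)|v_\parallel|$, of total norm at most $\|\Delta\|_*/(1-\delta)$. By Proposition 5.1, this decomposition defines a timelike chain when $x,y$ are near $z$. This proves (5.4).

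The unit ball of $\|\cdot\|_*$ has Minkowski volume $2\omega_{n-1}$. Like the unit ball of any $n$-dimensional normed space, it has Hausdorff measure $\omega_n$. Thus $\mathfrak m=\frac{2\omega_{n-1}}{\omega_n}\mathcal H^n_d$ satisfies
$$\mathfrak m(A)=(1+o(1))\operatorname{vol}(F_zA),\tag{5.5}$$
uniformly for Borel sets $A$ in shrinking neighbourhoods of $z$.

The volume on the right does not involve the window. So for each $\varepsilon>0$, the measures of two such windows agree up to a factor $1+\varepsilon$ near each point of $\mathcal R$ in their overlap. They therefore agree on the overlap, and they glue to a Radon measure of full support.

To treat an arbitrary base point $o$, we show that it can be added to $P$. Up to affine maps and restriction, there are only countably many charts $F_z$. By Rademacher's theorem, $f_o\circ F_z^{-1}$ is differentiable at $0$ for almost every $z\in\mathcal R\cap U_o$. Take such a $z$, say with $o\ll z$, and let $\alpha$ join $z$ to $o$.

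By (5.1), a subsequence of $-F(\alpha_s)/s$ converges, as $s\downarrow0$, to a future unit vector $v$. The derivative of $f_o\circ F^{-1}$ in direction $v$ is $1$. The points $q_s=F^{-1}(sv)$ thus satisfy
$$\tau(z,q_s)=s+o(s),\qquad\tau(o,q_s)=\tau(o,z)+s+o(s).$$
Hence $\theta_z(o,q_s)\to0$, and $o$ is straight at $z$, as required.

Finally, topological dimension is at most Hausdorff dimension, and $X$ contains an open subset of $\mathbb R^n$. So its topological dimension is $n$. ∎

**Lemma 5.2 (Bishop inequality).** *For $z\in\mathcal R$ and Borel $A\subset\mathcal D$,*
$$\mathfrak m(\exp A)\le\int_A\Big(\frac{\operatorname{sn}|W|}{|W|}\Big)^{n-1}dW .$$

*Proof.* We may discard the preimage of $X\setminus\mathcal R$, and any Lebesgue null set. So consider a density point $W$ of $\mathcal D$ such that $w=\exp W\in\mathcal R$ and $F_w\circ\exp$ is differentiable at $W$ relative to $\mathcal D$. Call the derivative $J$. By (5.5) and the area formula, it suffices to bound $|\det J|$ by the integrand, with determinants taken relative to Minkowski volumes.

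Assume that $W$ is future-directed, and decompose relative to $W$. Then
$$\Phi(W,W+v)=\tfrac12h(v)+O(\|v\|^3),\qquad h(v)=v_\parallel^2-\Big(\frac{\operatorname{sn}|W|}{|W|}\Big)^2|v_\perp|^2.$$
Since $W$ is a density point, $\mathcal D$ contains points $W+sv+o(s)$ for every $v$. Lemma 4.4(b) and (5.1) give $\langle Jv,Jv\rangle\ge h(v)$ whenever $h(v)>0$. Lemma 4.4(d) gives equality for $v=W$.

The quadratic form $\langle J\cdot,J\cdot\rangle-h$ thus has a local minimum $0$ at $W$. It is therefore positive semidefinite, with $W$ in its kernel. So $J$ preserves the length of $W$, and it maps $W^\perp$ into $(JW)^\perp$ with norm at most $\operatorname{sn}|W|/|W|$. ∎

## 6. Proof of Theorem B

Geodesics are now future-directed and parametrized on $[0,1]$. Fix $t\in(0,1)$. By symmetry of the argument, assume that $\mu_0$ is absolutely continuous. Put
$$\chi(r)=r^p,\qquad A_s(x,y)=s\,\chi(\tau(x,y)/s).$$
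Concavity gives $A_1(x,y)\ge A_s(x,w)+A_{1-s}(w,y)$ for $x\ll w\ll y$.

### 6.1. Two tools

Let $v$ be a future timelike vector in a Minkowski space, and let $L=|v|$. Decomposing relative to $v$, define
$$\ell_v(W,h)=h\chi(L)+\chi'(L)(W-hv)_\parallel,$$
$$Q_{v,s}(\eta)=\frac{|\chi''(L)|}{s}\eta_\parallel^2+\chi'(L)\operatorname{ct}(sL)\,|\eta_\perp|^2 .$$
Let $W$ be timelike, with $W$ and $h$ of size $O(\varepsilon)$. If $w\ll y$ and $\operatorname{md}|wy|\ge\Phi(sv,W)$, Taylor expansion gives
$$\begin{aligned}|wy|&\ge sL-W_\parallel-\tfrac12\operatorname{ct}(sL)|W_\perp|^2-O(\varepsilon^3),\\A_{s-h}(w,y)&\ge s\chi(L)-\ell_v(W,h)-\tfrac12Q_{v,s}(W-hv)-O(\varepsilon^3).\end{aligned}\tag{6.1}$$
Likewise, if $x\ll w$ and $\operatorname{md}|xw|\ge\Phi(-sv,W)$, then
$$\begin{aligned}|xw|&\ge sL+W_\parallel-\tfrac12\operatorname{ct}(sL)|W_\perp|^2-O(\varepsilon^3),\\A_{s+h}(x,w)&\ge s\chi(L)+\ell_v(W,h)-\tfrac12Q_{v,s}(W-hv)-O(\varepsilon^3).\end{aligned}\tag{6.2}$$
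The errors are locally uniform in $(v,s)$ for $0<sL<D$.

**Lemma 6.1.** *Let $B$ be the unit ball of Euclidean $\mathbb R^n$. Let $\xi$ be a bounded random vector with density at most $1/(\lambda^n\operatorname{vol}B)$. Then $\xi$ can be coupled with a vector $\eta$, uniform on $B$, so that $\mathbb E\,\xi\cdot\eta\ge\lambda\,\mathbb E|\eta|^2$.*

*Proof.* This is a standard transport argument. By the Brenier–McCann theorem, the gradient of a convex function $\phi$ sends the uniform measure on $B$ to the law of $\xi$. The Monge–Ampère equation holds almost everywhere for its Alexandrov Hessian [Mc1, Theorem 4.4]. Thus $\det D^2\phi\ge\lambda^n$ almost everywhere, and so $\operatorname{div}\nabla\phi\ge n\lambda$ in distributions. Integration by parts gives
$$\int_B\nabla\phi\cdot\eta\,d\eta\ge n\lambda\int_B\frac{1-|\eta|^2}{2}\,d\eta=\lambda\int_B|\eta|^2d\eta.\qquad∎$$

### 6.2. Localization

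If $\gamma^1,\dots,\gamma^k\in\operatorname{supp}\Pi$ and $\gamma^i_0\ll\gamma^{i+1}_1$ cyclically, then
$$\sum_iA_1(\gamma^i_0,\gamma^{i+1}_1)\le\sum_iA_1(\gamma^i_0,\gamma^i_1).\tag{6.3}$$
Otherwise, by continuity, rerouting a small amount of mass would improve the coupling.

Suppose $\gamma,\gamma'\in\operatorname{supp}\Pi$ have $\gamma_t=\gamma'_t$. Then (6.3) and strict concavity show that they have equal lengths, and that both crossed concatenations are geodesics. Lemma 2.1(d) gives $\gamma=\gamma'$. So $e_t$ is injective on $\operatorname{supp}\Pi$.

The measure $\Pi$ is concentrated on countably many compact sets $\Gamma\subset\operatorname{supp}\Pi$ with two properties:

- all curves of $\Gamma$ lie in one window;
- $\gamma_0\ll\gamma'_t\ll\gamma_1$ for all $\gamma,\gamma'\in\Gamma$.

Fix such a $\Gamma$. The map $e_t|_\Gamma$ is a homeomorphism onto its image.

By (6.3), the diagonal of $\Gamma^2$ is cyclically monotone for the bounded cost $A_1(\gamma_0,\gamma_1')$. Rockafellar's construction [Vi, proof of Theorem 5.10] gives $\varphi,\psi:\Gamma\to\mathbb R$ with
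$$\psi(\gamma')-\varphi(\gamma)\ge A_1(\gamma_0,\gamma'_1),$$
with equality when $\gamma=\gamma'$. For $w$ near $e_t(\Gamma)$ and $s$ near $t$, put
$$S(w,s)=\sup_{\gamma\in\Gamma}\big[\varphi(\gamma)+A_s(\gamma_0,w)\big].$$
Then, for every $\gamma'\in\Gamma$,
$$\varphi(\gamma')+A_s(\gamma'_0,w)\le S(w,s)\le\psi(\gamma')-A_{1-s}(w,\gamma'_1).\tag{6.4}$$

### 6.3. Absolute continuity

We prove a version of Mather's shortening lemma [Vi, Chapter 8]. Let $\gamma,\gamma'\in\Gamma$ have endpoints $x,y$ and $x',y'$. Put $z=\gamma_t$, and suppose $d(z,\gamma'_t)\le r$ with $r>0$ small. Define
$$E(\gamma')=A_1(x',y')-A_t(x',z)-A_{1-t}(z,y').$$

Let $h=\Lambda r$ and $z'=\gamma'_{t+h}$. For any sufficiently large fixed $\Lambda$, Lemma 3.1(a,b) gives
$$r\le\tau(z,z')\le d(z,z')\le Cr.$$
Let $\sigma$ join $z'$ to $z$, and let $c=\langle\sigma,\gamma'^+\rangle$ at $z'$. By (2.1) and Lemma 3.1(a), $|c|\le\cosh\theta_{z'}(z,y')\le C$.

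In the Minkowski plane, take $v'$ on the future time axis with $|v'|=\tau(x',y')$. Take a past-directed $W^0$ with
$$|W^0|=|zz'|,\qquad\langle W^0,v'\rangle=c\,|W^0||v'|.$$
Then $W^0=O(r)$. By Lemma 2.1(c), $\langle\sigma,\gamma'^-\rangle\le-c$. Lemma 2.1(a) therefore allows us to apply both (6.1) and (6.2) at $z'$, with the data $(v',W^0,-h)$. The linear terms cancel, leaving
$$E(\gamma')\le\tfrac12\big(Q_{v',t+h}+Q_{v',1-t-h}\big)(W^0+hv')+O(r^3)\le Cr^2.\tag{6.5}$$

By (6.3),
$$\big[A_1(x,y')-A_t(x,z)-A_{1-t}(z,y')\big]+\big[A_1(x',y)-A_t(x',z)-A_{1-t}(z,y)\big]\le E(\gamma').$$
Both brackets are nonnegative, so both are $O(r^2)$. Since $\chi'>0>\chi''$, the first bracket gives
$$|xy'|-|xz|-|zy'|\le Cr^2,\qquad\big||zy'|-|zy|\big|\le Cr.\tag{6.6}$$
If $\beta$ joins $z$ to $y'$, it follows that
$$\langle\gamma^+,\beta\rangle\le-\langle\gamma^-,\beta\rangle\le\cosh\theta_z(x,y')\le1+Cr^2.$$
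Lemma 3.1(d) gives $d(y,y')\le Cr$. The second bracket gives the time reverse of (6.6), and $d(x,x')\le Cr$.

Thus $e_0\circ e_t^{-1}$ is Lipschitz on $e_t(\Gamma)$, so it sends null sets to null sets. Since $\mu_0$ is absolutely continuous, so is $(e_t)_\#(\Pi|_\Gamma)$. Hence $\mu_t=\rho_t\mathfrak m$. By injectivity of $e_t$, we have $(e_t)_\#(\Pi|_\Gamma)=\rho_t\mathfrak m|_{e_t(\Gamma)}$.

### 6.4. Blow-up

Assume for now that $\mu_1$ is also absolutely continuous. By Lusin's theorem, we may assume that $\rho_s\circ e_s$ is positive and continuous on $\Gamma$ for $s=0,t,1$.

For almost every $\gamma\in\Gamma$, the point $z=\gamma_t$ lies in $\mathcal R$ and is a Lebesgue density point of $e_t(\Gamma)$ in the chart $F=F_z$. Fix such a $\gamma$, of length $L$. We prove (1.1) for it.

By Lemma 4.4(b), logarithms of points of $\gamma$ on opposite sides of $z$ are antiparallel. So there is $v\in T_z$, with $|v|=L$, such that $\gamma_{t+s}$ has logarithm $sv$.

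Choose Borel logarithms $-tv^-$ of $x'$ and $(1-t)v^+$ of $y'$, as functions of $\gamma'\in\Gamma$. By (6.6), its time reverse and Lemma 4.4(b),
$$\|v^\pm-v\|\le C\,d(z,\gamma'_t).\tag{6.7}$$

Put
$$H=Q_{v,t}+Q_{v,1-t},\qquad M(\eta)=|\chi''(L)|\eta_\parallel^2+\frac{\chi'(L)}{L}|\eta_\perp|^2.$$
The form $M$ is minus the Hessian of $\chi(|\cdot|)$ at $v$. We use the same letters for the associated bilinear forms. Since
$$\operatorname{ct}(tL)+\operatorname{ct}((1-t)L)=\frac{\operatorname{sn}L}{\operatorname{sn}(tL)\operatorname{sn}((1-t)L)},$$
the form $H$ is positive definite, and
$$\det(H^{-1}M)=t(1-t)\Big(\frac{\operatorname{sn}(tL)\operatorname{sn}((1-t)L)}{L\operatorname{sn}L}\Big)^{n-1}.\tag{6.8}$$

Let $B=\{H\le1\}$, and let $\Gamma_\varepsilon=\{\gamma'\in\Gamma:\gamma'_t\in F^{-1}(\varepsilon B)\}$. By (5.5),
$$\Pi(\Gamma_\varepsilon)=(1+o(1))\,\rho_t(z)\,\varepsilon^n\operatorname{vol}B.\tag{6.9}$$
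Choose $\gamma'$ at random according to $\Pi$ conditioned on $\Gamma_\varepsilon$, and put
$$\zeta=F(\gamma'_t)/\varepsilon,\qquad\xi^\pm=(v^\pm-v)/\varepsilon.$$
As $\varepsilon\to0$, the law of $\zeta$ tends to the uniform law on $B$. The $\xi^\pm$ stay bounded by (6.7).

Take $h=\Lambda\varepsilon$. Fix $\Lambda$ so large that §6.3 applies and $B+\Lambda v$ lies in the open future cone. All errors below are uniform in $\gamma'\in\Gamma_\varepsilon$. We claim that
$$E(\gamma')\le\tfrac12\varepsilon^2H(\zeta)+o(\varepsilon^2).\tag{6.10}$$

By Lemma 4.1(a), the difference quotient of $F\circ\gamma'$ on $[t,t+h]$ is close to that on $[t,t+s]$, for small fixed $s$. As $\varepsilon\to0$, the latter tends to $F(\gamma_{t+s})/s$, which in turn tends to $v$ as $s\to0$. By (4.1), a logarithm $Z$ of $z'=\gamma'_{t+h}$ therefore satisfies
$$Z=\varepsilon\zeta+hv+o(\varepsilon).$$

Apply the first lines of (6.1) and (6.2), once at $z'$ and once at $z$. Using (6.7), we obtain, up to errors $O(\varepsilon^2)$,
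$$|zy'|\ge|z'y'|-W^0_\parallel,\qquad|z'y'|\ge|zy'|-Z_\parallel,$$
$$|x'z|\ge|x'z'|+W^0_\parallel,\qquad|x'z'|\ge|x'z|+Z_\parallel.$$
Hence $W^0_\parallel=-Z_\parallel+O(\varepsilon^2)$. Since $|W^0|=|Z|$, we also get $|W^0_\perp|^2=|Z_\perp|^2+O(\varepsilon^3)$. Substituting in (6.5) proves (6.10).

### 6.5. Averaging

For $\eta\in B$, let $w=F^{-1}(\varepsilon\eta+hv)$. By (5.1) and (4.1), $w\gg z$, and it has a logarithm $W=\varepsilon\eta+hv+o(\varepsilon)$, chosen in a Borel way. Define the Borel function
$$G_\varepsilon(\eta)=\varepsilon^{-2}\big[S(w,t+h)-S(z,t)-\ell_v(W,h)\big].$$
Also define
$$b^+=\varepsilon^{-2}\big[\psi(\gamma')-A_{1-t}(z,y')-S(z,t)\big],\qquad b^-=\varepsilon^{-2}\big[S(z,t)-\varphi(\gamma')-A_t(x',z)\big].$$
Then $b^++b^-=\varepsilon^{-2}E(\gamma')$.

Taylor expansion gives
$$\ell_{v^\pm}(W,h)=\ell_v(W,h)-\varepsilon^2M(\xi^\pm,\eta)+o(\varepsilon^2).$$
By Lemma 4.4(b), we may apply (6.1) with $v^+$ and (6.2) with $v^-$. Inserting these in (6.4), we get, uniformly in $\eta\in B$,
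$$\begin{aligned}G_\varepsilon(\eta)&\le b^+-M(\xi^+,\eta)+\tfrac12Q_{v,1-t}(\eta)+o(1),\\-G_\varepsilon(\eta)&\le b^-+M(\xi^-,\eta)+\tfrac12Q_{v,t}(\eta)+o(1).\end{aligned}$$
Taking $\gamma'=\gamma$ shows that $G_\varepsilon$ is bounded.

Let $\eta^+$ and $\eta^-$ each be uniform on $B$, coupled to $\gamma'$ in any way. Evaluate the first inequality at $\eta^+$ and the second at $\eta^-$. Add them and take expectations. The terms involving $G_\varepsilon$ cancel, because $\eta^+$ and $\eta^-$ have the same law. By (6.10),
$$\mathbb E\,M(\xi^+,\eta^+)+\mathbb E\,M(-\xi^-,\eta^-)\le\bar H+o(1),\qquad\bar H:=\frac1{\operatorname{vol}B}\int_BH>0.\tag{6.11}$$

It remains to choose the couplings. We have $y'=\exp\big((1-t)(v+\varepsilon\xi^+)\big)$, and $\rho_1(y')=\rho_1(y)+o(1)$ on $\Gamma_\varepsilon$. By Lemma 5.2 and (6.9), the law of $\xi^+$ has density at most
$$\frac{1+o(1)}{\operatorname{vol}B}\,\frac{\rho_1(y)}{\rho_t(z)}\,(1-t)\Big(\frac{\operatorname{sn}((1-t)L)}{L}\Big)^{n-1}.$$
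The same bound holds for $\xi^-$, with $\rho_0(x)$ and $t$ in place of $\rho_1(y)$ and $1-t$.

By (6.8), the vectors $\pm H^{-1}M\xi^\pm$ thus have densities at most $(1+o(1))/(\lambda_\pm^n\operatorname{vol}B)$, where
$$\lambda_+=\Theta_t(L)\Big(\frac{\rho_t(z)}{\rho_1(y)}\Big)^{1/n},\qquad\lambda_-=\Theta_{1-t}(L)\Big(\frac{\rho_t(z)}{\rho_0(x)}\Big)^{1/n}.$$
Apply Lemma 6.1 to each of them, with scalar product $H$, and glue the two couplings along $\gamma'$. The left side of (6.11) is then at least $(\lambda_++\lambda_--o(1))\bar H$. Hence $\lambda_++\lambda_-\le1$, which is (1.1).

If $\mu_1$ is not absolutely continuous, take $\eta^+$ independent of $\gamma'$. The first term of (6.11) then vanishes, and we obtain $\lambda_-\le1$. ∎

## 7. Precompactness and necessity of finite dimension

*Proof of Theorem C.* Let $a'$ lie one third of the way along a geodesic from $o$ to $a$. Use the window $I(a',b)$ with base point $o$. The constants of Lemma 3.1 then depend only on $\kappa,\delta,L$.

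Choose a regular point $z$ with $\tau(a',z)>\delta/4$ and $\tau(z,a)>\delta/4$. Choose $q\gg o$ near $a'$, straight at $z$, with $\tau(q,z)>\delta/4$. By (2.1), every $w\in I(a,b)$ that is straight at $z$ satisfies
$$\langle u_w,u_q\rangle\le\cosh\theta_z(q,w)\le C.$$
So $(|zw|,u_w)$ lies in the product of $[\delta/4,L]$ with a ball of fixed radius in hyperbolic $(n-1)$-space. For $\varepsilon<1$, this product is covered by $C\varepsilon^{-N}$ sets of diameter $\varepsilon$.

Straight points are dense. By Lemma 3.1(d), $I(a,b)$ is therefore covered by $C\varepsilon^{-N}$ sets of $d$-diameter at most $C\varepsilon$, with $C=C(\kappa,N,\delta,L)$. Its diameter is at most $2L$, and $\tau^2$ is $C$-Lipschitz by Lemma 3.1(a). Gromov's compactness theorem and the Arzelà–Ascoli theorem give the convergent subsequence. ∎

**Proposition 7.1.** *If a $\kappa$-space carries a full-support Radon measure $\nu$ satisfying $\mathsf{TMCP}^e(K',N)$ with $N<\infty$, then it is finite-dimensional.*

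*Proof.* In one window, choose a compact set $A$ with $\nu(A)>0$ and a nonempty open set $V$ such that $\tau$ is bounded below by a positive constant on $A\times V$.

For $x\in V$, contract the normalized measure $\nu|_A$ to $x$. The defining entropy inequality of $\mathsf{TMCP}^e$, together with Jensen's inequality, shows that the $t$-intermediate points have $\nu$-measure at least $c(1-t)^N$. For $t\ge\frac12$, these points lie within distance $C(1-t)$ of $x$ by Lemma 3.1(b), whose proof did not use finite dimension.

Hence $\nu(B_d(x,r))\ge c'r^N$ for all $x\in V$ and small $r$. It follows that $V$ has Hausdorff dimension at most $N$. ∎

## References

- [BGP] Yu. Burago, M. Gromov, G. Perelman, *A. D. Alexandrov spaces with curvature bounded below*, Russian Math. Surveys 47 (1992).
- [BHNR] T. Beran, J. Harvey, L. Napper, F. Rott, *A Toponogov globalisation result for Lorentzian length spaces*, arXiv:2309.12733.
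- [BKOR] T. Beran, M. Kunzinger, A. Ohanyan, F. Rott, *The equivalence of smooth and synthetic notions of timelike sectional curvature bounds*, Proc. Amer. Math. Soc. 153 (2025).
- [BKR] T. Beran, M. Kunzinger, F. Rott, *On curvature bounds in Lorentzian length spaces*, J. London Math. Soc. 110 (2024).
- [BNR] T. Beran, L. Napper, F. Rott, *Alexandrov's Patchwork and the Bonnet–Myers Theorem for Lorentzian length spaces*, arXiv:2302.11615.
- [BORS] T. Beran, A. Ohanyan, F. Rott, D. Solis, *The splitting theorem for globally hyperbolic Lorentzian length spaces with non-negative timelike curvature*, arXiv:2209.14724.
- [Br] M. Braun, *Rényi's entropy on Lorentzian spaces. Timelike curvature-dimension conditions*, J. Math. Pures Appl. 177 (2023).
- [BS] T. Beran, C. Sämann, *Hyperbolic angles in Lorentzian length spaces and timelike curvature bounds*, J. London Math. Soc. 107 (2023).
- [CGS] M. Che, S. Gieger, C. Sämann, *Doubling for chronological diamonds in Lorentzian geometry*, arXiv:2607.21423.
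- [CM] F. Cavalletti, A. Mondino, *Optimal transport in Lorentzian synthetic spaces, synthetic timelike Ricci curvature lower bounds and applications*, Camb. J. Math. 12 (2024).
- [CMS] D. Cordero-Erausquin, R. McCann, M. Schmuckenschläger, *A Riemannian interpolation inequality à la Borell, Brascamp and Lieb*, Invent. Math. 146 (2001).
- [EKS] M. Erbar, K. Kuwada, K.-T. Sturm, *On the equivalence of the entropic curvature-dimension condition and Bochner's inequality on metric measure spaces*, Invent. Math. 201 (2015).
- [Ke] C. Ketterer, *Convergence of Lorentzian spaces and curvature bounds for generalized cones*, arXiv:2605.11271.
- [KS] M. Kunzinger, C. Sämann, *Lorentzian length spaces*, Ann. Global Anal. Geom. 54 (2018).
- [Mc1] R. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).
- [Mc2] R. McCann, *Displacement convexity of Boltzmann's entropy characterizes the strong energy condition from general relativity*, Camb. J. Math. 8 (2020).
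- [McS] R. McCann, C. Sämann, *A Lorentzian analog for Hausdorff dimension and measure*, Pure Appl. Anal. 4 (2022).
- [MiS] E. Minguzzi, S. Suhr, *Lorentzian metric spaces and their Gromov–Hausdorff convergence*, arXiv:2209.14384.
- [MoS] A. Mondino, C. Sämann, *Lorentzian Gromov–Hausdorff convergence and pre-compactness*, arXiv:2504.10380.
- [Pe] A. Petrunin, *Alexandrov meets Lott–Villani–Sturm*, Münster J. Math. 4 (2011).
- [Pl] C. Plaut, *Spaces of Wald–Berestovskii curvature bounded below*, J. Geom. Anal. 6 (1996).
- [SV] C. Sormani, C. Vega, *Null distance on a spacetime*, Class. Quantum Grav. 33 (2016).
- [Vi] C. Villani, *Optimal Transport: Old and New*, Springer, 2009.
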